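\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Char}{{\mathrm{Char}}}
\newcommand{\Frob}{{\mathrm{Frob}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Nm}{{\mathrm{Nm}}}
\newcommand{\Tr}{{\mathrm{Tr}}}
\newcommand{\ord}{{\mathrm{ord}}}
\newcommand{\Sel}{{\mathrm{Sel}}}
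\newcommand{\PR}{{\mathrm{PR}}}
\newcommand{\MSD}{{\mathrm{MSD}}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The $\mu$-invariant of elliptic curves over $\BZ_p^2$-extensions at the primes $5$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(K,p)$ be $(\BQ(i),5)$ or $(\BQ(\sqrt{-3}),7)$, and let $E/\BQ$ be an elliptic curve with good ordinary reduction at $p$ and conductor prime to the discriminant of $K$. Assume that the mod $p$ representation of $E$ is surjective.
We prove that the ordinary Selmer group of $E$ over the $\BZ_p^2$-extension of $K$ and Perrin-Riou's two-variable $p$-adic $L$-function both have $\mu$-invariant zero, for either root number.
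As an application, the $\mu$-invariant of $E$ vanishes over all but finitely many $\BZ_p$-extensions of $K$. We do not show that the cyclotomic extension is one of them, so Greenberg's original conjecture remains open at these primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\BQ$ be an elliptic curve of conductor $N$, and $p$ an odd prime of good ordinary reduction. Write $\bar\rho_E:G_\BQ\to\Aut(E[p])$ for the mod $p$ representation. We fix an isomorphism $\BC\simeq\overline{\BQ}_p$ and denote by $v$ the resulting valuation on $\BC$, with $v(p)=1$.

A main conjecture identifies the characteristic ideal of a Selmer group with the ideal generated by a $p$-adic $L$-function. It does not say whether this ideal is divisible by $p$. The exponent of $p$ in it is the $\mu$-invariant, which governs the leading term in the growth of the Selmer groups in the tower.

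Let $K$ be an imaginary quadratic field of discriminant $D_K$ prime to $N$, in which $p$ splits. Let $K_\infty$ be its $\BZ_p^2$-extension, and put $\Gamma_K=\Gal(K_\infty/K)$ and $\Lambda_K=\BZ_p[[\Gamma_K]]$. Inside $K_\infty$ lie the cyclotomic and anticyclotomic $\BZ_p$-extensions $K_\infty^+$ and $K_\infty^-$ and, for each prime $\fp\mid p$, the $\BZ_p$-extension $K_\infty^\fp$ unramified outside $\fp$. We study the two objects compared in the main conjecture of \cite{SU,BCS,YZ}:
\begin{enumerate}
\item the Pontryagin dual $\CX_\ord(E/K_\infty)$ of the ordinary Selmer group;
\item Perrin-Riou's $p$-adic $L$-function $\CL_p^\PR(E/K)\in\Lambda_K$.
\end{enumerate}
We write $\CX_\ord(E/\BQ_\infty)$ for the dual Selmer group over the cyclotomic $\BZ_p$-extension of $\BQ$.

\begin{conj}\label{conj}
Suppose that $\bar\rho_E|_{G_K}$ is irreducible.
\begin{enumerate}
\item $\mu(\CX_\ord(E/\BQ_\infty))=0$.
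\item $\mu(\CX_\ord(E/K_\infty))=0$, and $p\nmid\CL_p^\PR(E/K)$.
\end{enumerate}
\end{conj}

Part (1) is the residually irreducible case of Greenberg's conjecture \cite[Conjecture 1.11]{Gre}. Part (2) is its two-variable form. It is weaker, since it follows from part (1) and its analytic counterpart for $E$ and the quadratic twist $E^K$.

\subsection{Main result}

We consider the two pairs
\begin{equation}\tag{Unit}\label{Unit}
(K,p)=(\BQ(i),5)\qquad\text{or}\qquad (K,p)=(\BQ(\sqrt{-3}),7).
\end{equation}
In both cases $K$ has class number one, and $\CO_K^\times\to(\CO_K/\fp)^\times$ is bijective for each $\fp\mid p$.

\begin{thm}\label{main}
Assume \eqref{Unit}. Let $E/\BQ$ be an elliptic curve with good ordinary reduction at $p$ and conductor prime to $D_K$, such that $\bar\rho_E|_{G_K}$ is absolutely irreducible.
\begin{enumerate}
\item For each $\fp\mid p$, the image of $\CL_p^\PR(E/K)$ in $\BZ_p[[\Gal(K_\infty^\fp/K)]]$ is not divisible by $p$. In particular, $p\nmid\CL_p^\PR(E/K)$.
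\item If $\bar\rho_E$ is surjective, then $\CX_\ord(E/K_\infty)$ is a torsion $\Lambda_K$-module with $\mu$-invariant zero. Thus Conjecture~\ref{conj}(2) holds.
\end{enumerate}
\end{thm}

There is no hypothesis on the root number, the rank, the Tamagawa numbers or the height of $E$, and $p$ may be anomalous.

Two routes to Conjecture~\ref{conj}(2) have been used before. The first is the anticyclotomic line. When the root number of $E/K$ is $+1$ and $\bar\rho_E$ is suitably ramified at the inert primes of bad reduction, the theorems of Vatsal \cite{Vat} and Pollack--Weston \cite{PW} apply. When the root number is $-1$, the function $\CL_p^\PR(E/K)$ vanishes identically on this line. This is why Yan--Zhu \cite{YZ} prove their main conjecture by passing to a second $p$-adic $L$-function, and their work leaves the $\mu$-invariant of $\CL_p^\PR(E/K)$ undetermined.

The second route is the cyclotomic line. He--Yan \cite{HY} proved the analytic form of Conjecture~\ref{conj}(1) for $p=2,3$, and reduced the case $p\ge5$ to a conjecture on the joint distribution of cusps. For a fixed curve, Conjecture~\ref{conj}(1) holds at all but finitely many primes by \cite{Large}; see also \cite{PT}. As the finite set depends on $E$, this does not settle any fixed prime $p\ge5$ for all curves.

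We use a third line, the extension $K_\infty^\fp/K$. Theorem~\ref{main}(1) is an analogue, for the pairs \eqref{Unit}, of the theorem of Gillard \cite{Gil} and Schneps \cite{Sch} on curves with complex multiplication by $K$. Modular symbols along this line were studied by Kwon \cite{Kw1,Kw2}, who extended the homological method of Kim--Sun \cite{KS} and obtained non-vanishing, up to a tame twist, modulo a positive proportion of primes. We need non-vanishing modulo one specified prime.

\begin{remark}
Theorem~\ref{main} falls short of Conjecture~\ref{conj}(1), which is the main open problem here, and it treats only two fields. Our argument shows that a measure on $\BZ_p^\times$ is nonzero modulo $p$. To pass to the quotient $\BZ_p^\times/\mu_{p-1}$, we need $\mu_{p-1}$ to consist of global units. This fails over $\BQ$ for every $p\ge5$.
\end{remark}

As an application, we control Selmer groups over towers which need not be abelian.

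\begin{cor}\label{cor}
In the situation of Theorem~\ref{main}(2), let $\Sigma$ be a finite set of places of $K$ containing those dividing $pN\infty$. Then all but finitely many $\BZ_p$-extensions $F/K$ have the following properties.
\begin{enumerate}
\item $\Sel_{p^\infty}(E/F)^\vee$ is finitely generated over $\BZ_p$; that is, it is a torsion Iwasawa module with $\mu=0$.
\item Let $L/K$ be a Galois extension, unramified outside $\Sigma$, whose group is a pro-$p$ $p$-adic Lie group. Then $\Sel_{p^\infty}(E/LF)^\vee$ is finitely generated over $\BZ_p[[\Gal(LF/F)]]$. In particular, $E(LF)$ has finite rank if $L/K$ is a finite Galois $p$-extension.
\end{enumerate}
\end{cor}

\subsection{Strategy}

On $K_\infty^\fp/K$, the function $\CL_p^\PR(E/K)$ has the same valuations, up to a constant, as a measure built from the modular symbol of the base change of $E$ to $K$. By \eqref{Unit}, this measure vanishes modulo $p$ only if the symbol is constant modulo $p$ on the fractions with $\fp$-power denominator. Vaserstein's theorem on elementary matrices then makes the symbol Eisenstein, which is impossible. The use of the congruence subgroup property for such a purpose, when the global units exhaust the torsion, is due over $\BQ$ to He--Yan \cite{HY}.

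The constant is a ratio of periods. Such ratios were studied by Tilouine--Urban \cite{TU} under further hypotheses. We need only one inequality, which we obtain from a non-vanishing theorem of \cite{HY} at the auxiliary prime $2$ or $3$.

To pass to the Selmer group, we cannot quote the two-variable main conjecture, because the proofs in \cite{BCS,YZ} take $D_K$ odd and different from $-3$. We instead combine the divisibility of Skinner--Urban away from cyclotomic primes, in the form isolated by Yan--Zhu, with Kato's divisibility on the cyclotomic line. This adapts the specialization argument of \cite{SU}, and is enough to determine the $\mu$-invariant.

\section{Selmer groups}

From now on $(K,p)$ satisfies \eqref{Unit} and $E$ is as in Theorem~\ref{main}. Put $\CO=\CO_K$, $\Gamma_K^\pm=\Gal(K_\infty^\pm/K)$ and $\Lambda_K^+=\BZ_p[[\Gamma_K^+]]$. We identify $\Lambda_K^+$ with the Iwasawa algebra of $\BQ_\infty/\BQ$. The decomposition $\Gamma_K=\Gamma_K^+\times\Gamma_K^-$ makes $\Lambda_K$ a power series ring in one variable over $\Lambda_K^+$. We write $G\mapsto G^+$ for the projection $\Lambda_K\to\Lambda_K^+$.

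\subsection{Imprimitive and residual Selmer groups}

Let $\Sigma$ be a finite set of places of $K$ containing those dividing $pN\infty$, and $K_\Sigma$ the maximal extension of $K$ unramified outside $\Sigma$. Let $\tilde E$ denote the reduction of $E$ at $p$.

\begin{defn}
For a pro-$p$ Galois extension $M/K$ contained in $K_\Sigma$, set
\begin{align*}
\Sel^\Sigma(M)&=\ker\Bigl(H^1(K_\Sigma/M,E[p^\infty])\to\prod_{w\mid p}H^1(I_w,\tilde E[p^\infty])\Bigr),\\
S^\Sigma(M)&=\ker\Bigl(H^1(K_\Sigma/M,E[p])\to\prod_{w\mid p}H^1(I_w,\tilde E[p])\Bigr),
\end{align*}
where $I_w\subset G_M$ is an inertia group at $w$.
\end{defn}

The classical Selmer group $\Sel_{p^\infty}(E/M)$ is contained in $\Sel^\Sigma(M)$. By Shapiro's lemma and \cite[Lemma 2.2]{YZ}, the dual of $\Sel^\Sigma(K_\infty)$ is the imprimitive module $\CX_\ord^\Sigma(E/K_\infty)$ of \cite{YZ}. The module $\CX_\ord(E/K_\infty)$ is dual to the subgroup of classes that are locally trivial at the places not dividing $p$.

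\begin{lem}\label{residual}
We have $E(M)[p]=0$ and $S^\Sigma(M)=\Sel^\Sigma(M)[p]$.
\end{lem}

\begin{proof}
A pro-$p$ group acting on a nonzero finite $p$-group fixes a nonzero element. Since $E(K)[p]=0$, the first assertion follows. It gives $H^1(K_\Sigma/M,E[p])=H^1(K_\Sigma/M,E[p^\infty])[p]$. The group $I_w$ acts trivially on $\tilde E[p^\infty]$, so $H^1(I_w,\tilde E[p])\to H^1(I_w,\tilde E[p^\infty])$ is injective. Hence the two local conditions agree.
\end{proof}

\begin{lem}\label{control}
Suppose that $M$ contains a $\BZ_p$-extension $F$ of $K$, and that $H=\Gal(M/F)$ is a $p$-adic Lie group. Then $S^\Sigma(F)\to S^\Sigma(M)^H$ is injective with finite cokernel.
\end{lem}

\begin{proof}
As $E(M)[p]=0$, restriction identifies $H^1(K_\Sigma/F,E[p])$ with $H^1(K_\Sigma/M,E[p])^H$. This gives the injectivity. It also embeds the cokernel in $\prod_w\Hom(J_w,\tilde E[p])$, where $w$ runs over the places of $F$ above $p$ and $J_w\subset H$ is an inertia group. Each $J_w$ is a closed subgroup of $H$, hence topologically finitely generated, so each factor is finite.

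There are finitely many factors. Indeed, if $\fp=(\varpi)$ divides $p$, then $\varpi$ has infinite order in $\CO_{\bar\fp}^\times$. By class field theory the decomposition group of $\fp$ is therefore open in $\Gamma_K$.
\end{proof}

\subsection{Characteristic ideals}

\begin{prop}\label{algebra}
The modules $\CX_\ord(E/K_\infty)$ and $\CX_\ord^\Sigma(E/K_\infty)$ are finitely generated and torsion over $\Lambda_K$. Moreover:
\begin{enumerate}
\item if $\mu(\CX_\ord(E/K_\infty))=0$, then $\mu(\CX_\ord^\Sigma(E/K_\infty))=0$;
\item if $\Phi$ generates $\Char_{\Lambda_K}(\CX_\ord(E/K_\infty))$, then
\[
\Char_{\Lambda_K^+}(\CX_\ord(E/\BQ_\infty))\cdot\Char_{\Lambda_K^+}(\CX_\ord(E^K/\BQ_\infty))\subset(\Phi^+).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For the torsion assertions, see \cite[Lemma 2.8 and Corollary 2.9]{YZ}. The same corollary shows that $\Char_{\Lambda_K}(\CX_\ord^\Sigma(E/K_\infty))$ divides $\Phi\prod_\fq P_\fq(\Frob_\fq^{-1})$. Here $\fq$ runs over the primes of $\Sigma$ not above $p$, and $P_\fq\in\BZ_p[X]$ has constant term $1$. Since $\Frob_\fq$ has infinite order in $\Gamma_K$, none of these Euler factors is divisible by $p$. This proves (1). Part (2) is \cite[Lemma 5.3]{YZ}.
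\end{proof}

\section{\texorpdfstring{$p$-adic $L$-functions}{p-adic L-functions}}

Fix a prime $\fp=(\varpi)$ of $K$ above $p$, and let $\alpha$ be the unit root of $X^2-a_p(E)X+p$. A character $\chi$ of $(\CO/m)^\times/\CO^\times$ is regarded as a character of ideals by $(a)\mapsto\chi(a)$, and as a Galois character by means of arithmetic Frobenius elements.

By \eqref{Unit}, the group $\CO_\fp^\times/\CO^\times$ is isomorphic to $\BZ_p$. So $K_\infty^\fp$ is the whole ray class field modulo $\fp^\infty$, and
\begin{equation}\label{ray}
\Gamma^\fp:=\Gal(K_\infty^\fp/K)=\CO_\fp^\times/\CO^\times.
\end{equation}
A nontrivial finite order character of $\Gamma^\fp$ has conductor $\fp^n$ with $n\ge2$. We shall use the classical fact that the Gauss sum of a primitive character modulo $p^n$, with $n\ge2$, is $p^{n/2}$ times a root of unity.

\subsection{\texorpdfstring{Perrin-Riou's $p$-adic $L$-function}{Perrin-Riou's p-adic L-function}}

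Let $f_E$ be the newform of $E$, let $\pi_E:X_0(N)\to E$ be a modular parametrization, and let $c_E$ be its Manin constant. Put
\[
\Omega_{E/K}=\frac{8\pi^2c_E^2}{\deg\pi_E}\int_{X_0(N)}|f_E|^2\,dx\,dy .
\]
We normalize $\CL_p^\PR(E/K)\in\Lambda_K$ as in \cite[Theorem 3.3 and Definition 3.4]{YZ}. For a nontrivial character $\xi$ of $\Gamma^\fp$ of conductor $\fp^n$, the interpolation formula reads
\[
\CL_p^\PR(E/K)(\xi)=W(\xi)\,p^{n/2}\alpha^{-n}\,\frac{L(E/K,\xi^{-1},1)}{\Omega_{E/K}},
\]
where $W(\xi)$ is the Artin root number. It is a root of unity by the fact just recalled, so
\begin{equation}\label{PRval}
v\bigl(\CL_p^\PR(E/K)(\xi)\bigr)=\frac n2+v\Bigl(\frac{L(E/K,\xi^{-1},1)}{\Omega_{E/K}}\Bigr).
\end{equation}

Let $\Omega_E^\pm$ be the integrals of a N\'eron differential $\omega_E$ over generators of $H_1(E(\BC),\BZ)^\pm$.

\begin{lem}\label{periods}
We have $v(\Omega_{E/K})=v(\Omega_E^+\Omega_{E^K}^+)$.
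\end{lem}

\begin{proof}
Since $\pi_E^*\omega_E=2\pi i\,c_Ef_E(z)\,dz$, the number $\Omega_{E/K}$ is twice the covolume of the period lattice of $\omega_E$. It thus equals $|\Omega_E^+\Omega_E^-|$ up to a power of $2$. The isomorphism $E\simeq E^K$ over $K$ exchanges the two signs in homology. It also matches the N\'eron differentials up to a $p$-adic unit, because both curves have good reduction at $p$. Hence $v(\Omega_E^-)=v(\Omega_{E^K}^+)$.
\end{proof}

We record the two known divisibilities that we need.

\begin{thm}\label{div}
Let $\Phi$ generate $\Char_{\Lambda_K}(\CX_\ord(E/K_\infty))$.
\begin{enumerate}
\item There is a nonzero $s\in\Lambda_K^+$ such that $\CL_p^\PR(E/K)$ divides $s\Phi$ in $\Lambda_K$.
\item We have $\CL_p^\PR(E/K)^+\ne0$. If $\bar\rho_E$ is surjective, then $\Phi^+$ divides $\CL_p^\PR(E/K)^+$ in $\Lambda_K^+$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is \cite[Corollary 4.6]{YZ}, which is deduced there from \cite[Theorem 7.7 and Proposition 13.6(1)]{SU}. It involves neither the Heegner hypothesis nor the BDP $p$-adic $L$-function.

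By \cite[Proposition 3.7]{YZ}, $\CL_p^\PR(E/K)^+$ is a unit multiple of the product of the Mazur--Swinnerton-Dyer $p$-adic $L$-functions $\CL_p^\MSD(E/\BQ)$ and $\CL_p^\MSD(E^K/\BQ)$. Both are nonzero by \cite{Roh}.

Suppose that $\bar\rho_E$ is surjective. As $p\ge5$, the $p$-adic representation of $E$ is then surjective \cite[Chapter IV, \S3.4]{Ser}. Taking commutators, we see that the image of the $p$-adic representation of $E^K$ contains $\SL_2(\BZ_p)$. Kato's theorem \cite[Theorem 17.4]{Kato} therefore gives
\[
\CL_p^\MSD(E'/\BQ)\in\Char_{\Lambda_K^+}(\CX_\ord(E'/\BQ_\infty))\qquad(E'=E,\ E^K);
\]
see also \cite[Theorem 5.2]{YZ}. Now apply Proposition~\ref{algebra}(2).
\end{proof}

\subsection{\texorpdfstring{The modular symbol over $K$}{The modular symbol over K}}

Write $L(E/K,s)=\sum_\fa a_\fa\Nm(\fa)^{-s}$, and let $\fN$ be the conductor of $E$ over $K$. It is prime to $p$. Let $\Gamma_0(\fN)$ be the group of matrices in $\GL_2(\CO)$ whose lower left entry lies in $\fN$. For a primitive character $\chi$ of $(\CO/m)^\times/\CO^\times$, put
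\[
\tau(\chi)=\sum_{a\in(\CO/m)^\times}\chi(a)\,e^{2\pi i\Tr(a/(m\sqrt{D_K}))},
\qquad
L(E/K,\chi,s)=\sum_{(\fa,m)=1}a_\fa\chi(\fa)\Nm(\fa)^{-s}.
\]

\begin{thm}\label{symbol}
There are a function $\phi:\BP^1(K)\to\BC$ with $\phi(\infty)=0$ and a constant $C\in\BC^\times$ with the following properties.
\begin{enumerate}
\item For $\gamma\in\Gamma_0(\fN)$ and $r\in\BP^1(K)$, we have $\phi(\gamma r)=\phi(r)+\phi(\gamma\infty)$.
\item For every prime element $\lambda\nmid\fN$ and every $r\in K$,
\[
a_{(\lambda)}\phi(r)=\phi(\lambda r)+\sum_{b\in\CO/\lambda}\phi\Bigl(\frac{r+b}{\lambda}\Bigr).
\]
\item For every primitive character $\chi$ of $(\CO/m)^\times/\CO^\times$,
\[
\sum_{a\in(\CO/m)^\times}\chi(a)\phi(a/m)=C\,\tau(\chi)\,L(E/K,\chi^{-1},1).
\]
\end{enumerate}
\end{thm}

\begin{proof}
This is the standard theory of Bianchi modular symbols in class number one; see \cite[\S2]{CW} or \cite[\S\S1--2]{Wil}. We recall the construction.

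Since $\bar\rho_E|_{G_K}$ is absolutely irreducible, $E$ does not have complex multiplication by $K$. So the base change of $f_E$ to $K$ is cuspidal, of weight two, level $\fN$ and trivial central character. Its newvector gives a closed $\Gamma_0(\fN)$-invariant $1$-form $\omega$ on hyperbolic space $\BC\times\BR_{>0}$, rapidly decreasing at the cusps. The $dt$-component of $\omega$ at $(z,t)$ is
\[
\sum_{0\ne\beta\in\CO}a_{(\beta)}\,t^2K_0\Bigl(\frac{4\pi|\beta|t}{\sqrt{|D_K|}}\Bigr)e^{2\pi i\Tr(\beta z/\sqrt{D_K})}\,\frac{dt}{t},
\]
where $K_0$ is the Bessel function. Set $\phi(r)=\int_r^\infty\omega$. Then (1) expresses the invariance of $\omega$, (2) is the Hecke relation, and (3) is the Mellin transform of the twisted expansion.
\end{proof}

By (1), we have
\begin{equation}\label{affine}
\phi(ur+b)=\phi(r)\qquad(u\in\CO^\times,\ b\in\CO,\ r\in K).
\end{equation}

To compare $C$ with the N\'eron periods, we use the following result.

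\begin{thm}[He--Yan]\label{HYthm}
Let $\ell\in\{2,3\}$. Let $g$ be a newform of weight two and trivial character whose mod $p$ representation is absolutely irreducible, where $p\geq 5$. Let $\Omega_g^+$ be a period that makes the plus modular symbol of $g$ integral and nonzero modulo the prime above $p$. Then, for all sufficiently large $n$ and every character $\eta$ of conductor $\ell^n$ of the cyclotomic $\BZ_\ell$-extension of $\BQ$,
\[
v\bigl(L(g,\eta^{-1},1)/\Omega_g^+\bigr)=0.
\]
\end{thm}

\begin{proof}
Combine Theorems 1.5 and 1.12 of \cite{HY} with Proposition 3.9 there. The roles of the letters $p$ and $\ell$ are reversed in that paper. The Gauss sum and the factor $2$ in its normalization are $p$-adic units.
\end{proof}

\begin{cor}\label{aux}
There is a primitive character $\chi_0$ of $(\CO/m)^\times/\CO^\times$, with $m$ prime to $p$, such that
\[
v\bigl(L(E/K,\chi_0^{-1},1)/\Omega_{E/K}\bigr)\le0.
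\]
\end{cor}

\begin{proof}
Let $E'$ be $E$ or $E^K$, with newform $g$. Since $E'[p]$ is irreducible, $E'$ is linked to the optimal curve in its class by an isogeny of degree prime to $p$. The Manin constant of the optimal curve is prime to $p$ by \cite[Corollary 4.1]{Maz}. So the lattice of periods of $2\pi i\,g(z)\,dz$ and the N\'eron lattice of $E'$ agree after tensoring with $\BZ_{(p)}$. Hence the plus modular symbol of $g$, divided by $\Omega_{E'}^+$, takes a value that is a $p$-adic unit. This gives $v(\Omega_g^+)\le v(\Omega_{E'}^+)$.

Take $\ell=3$ if $K=\BQ(i)$, and $\ell=2$ if $K=\BQ(\sqrt{-3})$. Choose $\eta$ of conductor $\ell^n$, with $n$ so large that Theorem~\ref{HYthm} applies to both $E$ and $E^K$ and that the twisted Euler factors at $\ell$ are trivial. Since $\ell$ is unramified in $K$, the character $\chi_0=\eta\circ\Nm$ is primitive modulo $m=\ell^n$. We have
\[
L(E/K,\chi_0^{-1},1)=L(E,\eta^{-1},1)\,L(E^K,\eta^{-1},1),
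\]
and Lemma~\ref{periods} finishes the proof.
\end{proof}

In particular $\phi\ne0$, by Theorem~\ref{symbol}(3). The group $\Gamma_0(\fN)$ is finitely generated and has finitely many orbits on $\BP^1(K)$. By Theorem~\ref{symbol}(1), all values of $\phi$ therefore lie in the group generated by finitely many of them. We rescale $\phi$ and $C$ so that
\[
\min_{r\in K}v(\phi(r))=0.
\]
Then $\phi$ takes values in the ring of integers $A$ of a finite extension of $\BQ_p$. Let $k$ be the residue field of $A$. The reduction $\bar\phi:\BP^1(K)\to k$ is not identically zero.

\begin{lem}\label{constant}
With this normalization, $v(C\,\Omega_{E/K})\ge0$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{symbol}(3) to $\chi_0$. The left side is integral. The Gauss sum $\tau(\chi_0)$ is a $p$-adic unit, since it divides $\Nm(m)$. So $v(C\,L(E/K,\chi_0^{-1},1))\ge0$, and we conclude by Corollary~\ref{aux}.
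\end{proof}

\subsection{\texorpdfstring{The $p$-adic $L$-function of the symbol}{The p-adic L-function of the symbol}}

For $r\in K$ put $\phi_\alpha(r)=\phi(r)-\alpha^{-1}\phi(\varpi r)$. Since $a_\fp=\alpha+p/\alpha$, Theorem~\ref{symbol}(2) and \eqref{affine} give
\[
\sum_{b\in\CO/\fp}\phi_\alpha\Bigl(\frac{r+b}{\varpi}\Bigr)
=a_\fp\phi(r)-\phi(\varpi r)-\frac p\alpha\phi(r)=\alpha\,\phi_\alpha(r).
\]
Hence the formula
\[
\nu(a+\fp^n\CO_\fp)=\alpha^{-n}\phi_\alpha(a/\varpi^n)\qquad(a\in\CO,\ n\ge0)
\]
defines an $A$-valued measure $\nu$ on $\CO_\fp$. It is invariant under $\CO^\times$ by \eqref{affine}, and
\begin{equation}\label{mass}
\nu(\CO_\fp^\times)=\nu(\CO_\fp)-\nu(\fp\CO_\fp)=(1-\alpha^{-1})^2\phi(0).
\end{equation}

\begin{defn}
Let $\CL_\fp(\phi)\in A[[\Gamma^\fp]]$ be the pushforward of $\nu|_{\CO_\fp^\times}$ to the quotient \eqref{ray}.
\end{defn}

\begin{prop}\label{compare}
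For every nontrivial finite order character $\xi$ of $\Gamma^\fp$,
\[
v\bigl(\CL_p^\PR(E/K)(\xi)\bigr)\le v\bigl(\CL_\fp(\phi)(\xi)\bigr).
\]
\end{prop}

\begin{proof}
Let $\fp^n$ be the conductor of $\xi$. The value $\phi(a/\varpi^{n-1})$ depends only on $a$ modulo $\fp^{n-1}$, so its sum against $\xi$ vanishes. Theorem~\ref{symbol}(3) then gives
\[
\CL_\fp(\phi)(\xi)=\alpha^{-n}\,C\,\tau(\xi)\,L(E/K,\xi^{-1},1).
\]
As $v(\tau(\xi))=n/2$, comparison with \eqref{PRval} yields
\[
v\bigl(\CL_\fp(\phi)(\xi)\bigr)=v\bigl(\CL_p^\PR(E/K)(\xi)\bigr)+v(C\,\Omega_{E/K}).
\]
Now use Lemma~\ref{constant}.
\end{proof}

\section{\texorpdfstring{The $\mu$-invariant over $K_\infty$}{The mu-invariant over the two-variable tower}}

\subsection{\texorpdfstring{Fractions with $\fp$-power denominator}{Fractions with prime power denominator}}

Put $R=\CO[1/\varpi]$ and
\[
\CG=\Bigl\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(R):\ a-1,\ c,\ d-1\in\fN R\Bigr\}.
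\]

\begin{thm}[Vaserstein]\label{Vas}
The group $\CG$ is generated by the matrices $\smat1x01$ with $x\in R$ and $\smat10y1$ with $y\in\fN R$.
\end{thm}

\begin{proof}
The ring $R$ is a ring of $S$-integers with infinitely many units. By \cite{Vas}, with the correction in \cite{Lie}, these matrices generate a normal subgroup of $\CG$ with quotient $SK_1(R,\fN R)$. This quotient is trivial by \cite[Theorem 3.6]{BMS}, because $S$ contains a finite place.
\end{proof}

\begin{prop}\label{nonconstant}
The function $\bar\phi$ is not constant on $R$.
\end{prop}

\begin{proof}
Suppose that $\bar\phi(r)=\bar\phi(0)$ for all $r\in R$. We first show that
\begin{equation}\label{edge}
\bar\phi(g0)-\bar\phi(g\infty)=\bar\phi(0)\qquad(g\in\CG).
\end{equation}
Multiplying the first column of $g$ by a suitable power of $\varpi$, we obtain a pair $(a,c)$ of coprime elements of $\CO$. Here $c\in\fN R\cap\CO=\fN$, since $\fp\nmid\fN$. Choose $\gamma\in\Gamma_0(\fN)$ with first column $(a,c)$. Then $\gamma^{-1}g$ is an upper triangular element of $\GL_2(R)$, so it fixes $\infty$ and sends $0$ into $R$. By Theorem~\ref{symbol}(1), the left side of \eqref{edge} equals $\bar\phi(\gamma^{-1}g0)-\bar\phi(\infty)=\bar\phi(0)$.

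Consider the function
\[
h(g)=\bar\phi(g\infty)=\bar\phi(g0)-\bar\phi(0)
\]
on $\CG$. By the first expression, it is invariant under right multiplication by upper unipotent matrices. By the second, it is invariant under right multiplication by lower unipotent matrices. Theorem~\ref{Vas} shows that $h$ is constant, and $h(1)=0$. Hence, by Theorem~\ref{symbol}(1),
\begin{equation}\label{boundary}
\bar\phi(\gamma r)=\bar\phi(r)\qquad(\gamma\in\CG\cap\SL_2(\CO),\ r\in\BP^1(K)).
\end{equation}

Two primitive vectors of $\CO^2$ that are congruent modulo $\fN$ lie in the same orbit of the principal congruence subgroup of level $\fN$. To see this, one may assume that one of them is $(1,0)$. Complete the other to a matrix $\smat xbyd\in\SL_2(\CO)$, and multiply on the right by $\smat1{-b}01$. It follows from \eqref{boundary} that, for coprime $x,y\in\CO$, the value $\bar\phi(x/y)$ depends only on $(x,y)$ modulo $\fN$.

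Choose $r=x/y\in K$, with $x,y$ coprime, such that $\bar\phi(r)\ne0$. Let $\lambda\equiv1\pmod{p\fN}$ be a prime element. The points $\lambda r$ and $(r+b)/\lambda$ are represented by the vectors $(\lambda x,y)$ and $(x+by,\lambda y)$. Each of these is either primitive or $\lambda$ times a primitive vector. The primitive vectors so obtained are congruent modulo $\fN$ to $(x,y)$ and $(x+by,y)$ respectively. Thus $\bar\phi(\lambda r)=\bar\phi(r)$ and $\bar\phi((r+b)/\lambda)=\bar\phi(r+b)=\bar\phi(r)$. Theorem~\ref{symbol}(2) now gives
\[
a_{(\lambda)}\equiv1+\Nm(\lambda)\equiv2\pmod p.
\]

Let $K'$ be the ray class field of $K$ modulo $p\fN$. By the Chebotarev density theorem, every element of $\bar\rho_E(G_{K'})$ has trace $2$ and determinant $1$. So $\bar\rho_E(G_{K'})$ is a $p$-group, and $E[p]^{G_{K'}}\ne0$. This subspace is $G_K$-stable, hence equal to $E[p]$. Then $\bar\rho_E(G_K)$ is a quotient of the abelian group $\Gal(K'/K)$, which contradicts absolute irreducibility.
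\end{proof}

\begin{cor}\label{muB}
The image of $\CL_\fp(\phi)$ in $k[[\Gamma^\fp]]$ is nonzero.
\end{cor}

\begin{proof}
Let $n\ge1$, and let $a\in\CO$ be prime to $\fp$. By \eqref{Unit}, the $p-1$ classes $ua+\fp^n\CO_\fp$ with $u\in\CO^\times$ are distinct, and they all have the same measure. So $\CL_\fp(\phi)$ gives the mass $(p-1)\,\nu(a+\fp^n\CO_\fp)$ to their common image in $\Gamma^\fp$.

If the corollary were false, $\nu$ would therefore reduce to zero on $\CO_\fp^\times$. This means that $\bar\phi(a/\varpi^n)=\bar\alpha^{-1}\bar\phi(a/\varpi^{n-1})$ for all such $a$ and $n$. By induction and \eqref{affine},
\[
\bar\phi(a/\varpi^n)=\bar\alpha^{-n}\bar\phi(0).
\]
By \eqref{mass}, we would also have $\bar\alpha=1$ or $\bar\phi(0)=0$. In either case $\bar\phi$ is constant on $R$, contrary to Proposition~\ref{nonconstant}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

(1) By Corollary~\ref{muB} and the Weierstrass preparation theorem, $v(\CL_\fp(\phi)(\xi))$ tends to $0$ as the order of $\xi$ tends to infinity. By Proposition~\ref{compare}, there is then a finite order character $\xi$ of $\Gamma^\fp$ with $v(\CL_p^\PR(E/K)(\xi))<1$. So the image of $\CL_p^\PR(E/K)$ in $\BZ_p[[\Gamma^\fp]]$ is not divisible by $p$.

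(2) The module $\CX_\ord(E/K_\infty)$ is torsion by Proposition~\ref{algebra}. Let $\Phi$ generate its characteristic ideal, and write $\CL=\CL_p^\PR(E/K)$. In the unique factorization domain $\Lambda_K$, write
\[
\CL=GU,\qquad\Phi=GV,
\]
with $U$ and $V$ coprime.

By Theorem~\ref{div}(1), $U$ divides a nonzero element of $\Lambda_K^+$. Every prime element of $\Lambda_K^+$ remains prime in the power series ring $\Lambda_K$. After changing $G$, $U$ and $V$ by units, we may therefore assume that $U\in\Lambda_K^+$, so that $U^+=U$. By part (1), neither $G$ nor $U$ is divisible by $p$.

Theorem~\ref{div}(2) says that $G^+V^+$ divides $G^+U$, and that $G^+U\ne0$. Hence $V^+$ divides $U$. It follows that $p\nmid V^+$, and so $p\nmid V$. Therefore $p\nmid GV=\Phi$. \qed

\begin{remark}
The factor $G^+$ cancels in this argument, and nothing here prevents it from being divisible by $p$. This is why the proof gives no information on Conjecture~\ref{conj}(1).
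\end{remark}

\section{Applications}

In this section $\bar\rho_E$ is surjective, and $\Sigma$ is as in Corollary~\ref{cor}.

\begin{prop}\label{finite}
The group $S^\Sigma(F)$ is finite for all but finitely many $\BZ_p$-extensions $F/K$.
\end{prop}

\begin{proof}
By Theorem~\ref{main}(2) and Proposition~\ref{algebra}(1), the localization of $\CX_\ord^\Sigma(E/K_\infty)$ at the prime $p\Lambda_K$ is zero. By Lemma~\ref{residual},
\[
Y:=S^\Sigma(K_\infty)^\vee=\CX_\ord^\Sigma(E/K_\infty)/p\,\CX_\ord^\Sigma(E/K_\infty).
\]
So $Y$ is a finitely generated $\BF_p[[\Gamma_K]]$-module, killed by some nonzero $g\in\BF_p[[\Gamma_K]]$.

For a $\BZ_p$-extension $F/K$, let $\gamma_F$ be a topological generator of $\Gal(K_\infty/F)$. The element $\gamma_F-1$ generates the kernel of $\BF_p[[\Gamma_K]]\to\BF_p[[\Gal(F/K)]]$. This kernel is a prime ideal of height one, and it determines $F$. Hence $\gamma_F-1$ divides $g$ for only finitely many $F$.

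For every other $F$, the quotient $Y/(\gamma_F-1)Y$ is a finitely generated torsion module over $\BF_p[[\Gal(F/K)]]$, so it is finite. Its dual is $S^\Sigma(K_\infty)^{\Gal(K_\infty/F)}$, which contains $S^\Sigma(F)$ by Lemma~\ref{control}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $F$ be such that $S^\Sigma(F)$ is finite. Let $L$ be as in part (2), and put $M=LF$ and $H=\Gal(M/F)$. Then $M/K$ is a pro-$p$ Galois extension inside $K_\Sigma$, and $H$ is a $p$-adic Lie group. By Lemmas~\ref{residual} and \ref{control}, the group $\Sel^\Sigma(M)[p]^H$ is finite. Its dual is the quotient of the compact module $\Sel^\Sigma(M)^\vee$ by the maximal ideal of the local ring $\BZ_p[[H]]$. By Nakayama's lemma, $\Sel^\Sigma(M)^\vee$ is finitely generated over $\BZ_p[[H]]$, and so is its quotient $\Sel_{p^\infty}(E/M)^\vee$.

If $L/K$ is finite, this quotient is finitely generated over $\BZ_p$. The Kummer injection $E(M)\otimes\BQ_p/\BZ_p\hookrightarrow\Sel_{p^\infty}(E/M)$ and the vanishing of $E(M)[p]$ then bound the rank of $E$ over every finite subextension of $M/K$. This proves (2), and (1) is the case $L=K$.
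\end{proof}

\begin{thebibliography}{BMS}

\bibitem[BMS]{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES \textbf{33} (1967), 59--137.

\bibitem[BCS]{BCS} A. Burungale, F. Castella and C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, arXiv:2405.00270.

\bibitem[CW]{CW} J. E. Cremona and E. Whitley, \emph{Periods of cusp forms and elliptic curves over imaginary quadratic fields}, Math. Comp. \textbf{62} (1994), 407--429.

\bibitem[GC]{Large} \emph{On Greenberg's conjecture for elliptic curves}, preprint, arXiv:2612.29268.

\bibitem[Gil]{Gil} R. Gillard, \emph{Fonctions $L$ $p$-adiques des corps quadratiques imaginaires et de leurs extensions ab\'eliennes}, J. Reine Angew. Math. \textbf{358} (1985), 76--91.

\bibitem[Gre]{Gre} R. Greenberg, \emph{Iwasawa theory for elliptic curves}, in: Arithmetic theory of elliptic curves (Cetraro, 1997), Lecture Notes in Math. \textbf{1716}, Springer, 1999, 51--144.

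\bibitem[HY]{HY} W. He and X. Yan, \emph{Cusp distribution and $\ell$-divisibility of cyclotomic $L$-values}, arXiv:2612.21606.

\bibitem[Kat]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[KS]{KS} M. Kim and H.-S. Sun, \emph{Modular symbols and modular $L$-values with cyclotomic twists}, preprint.

\bibitem[Kw1]{Kw1} J. Kwon, \emph{Bianchi modular symbols and $p$-adic $L$-functions}, J. Number Theory (2023).

\bibitem[Kw2]{Kw2} J. Kwon, \emph{Automorphic symbols and automorphic $L$-values of $\GL(2)$ over imaginary quadratic fields}, arXiv:2610.11210.

\bibitem[Lie]{Lie} B. Liehl, \emph{On the group $\SL_2$ over orders of arithmetic type}, J. Reine Angew. Math. \textbf{323} (1981), 153--171.

\bibitem[Maz]{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

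\bibitem[PT]{PT} V. Pa\c{s}ol and G. C. \c{T}urca\c{s}, \emph{Cyclotomic Iwasawa invariants of newforms and Greenberg's conjecture}, arXiv:2612.43980.

\bibitem[PW]{PW} R. Pollack and T. Weston, \emph{On anticyclotomic $\mu$-invariants of modular forms}, Compos. Math. \textbf{147} (2011), 1353--1381.

\bibitem[Roh]{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

\bibitem[Sch]{Sch} L. Schneps, \emph{On the $\mu$-invariant of $p$-adic $L$-functions attached to elliptic curves with complex multiplication}, J. Number Theory \textbf{25} (1987), 20--33.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin, 1968.

\bibitem[SU]{SU} C. Skinner and E. Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. \textbf{195} (2014), 1--277.

\bibitem[TU]{TU} J. Tilouine and E. Urban, \emph{Integral period relations and congruences}, arXiv:1811.11166.

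\bibitem[Vas]{Vas} L. N. Vaserstein, \emph{The group $\SL_2$ over Dedekind rings of arithmetic type}, Mat. Sb. \textbf{89} (1972), 313--322.

\bibitem[Vat]{Vat} V. Vatsal, \emph{Special values of anticyclotomic $L$-functions}, Duke Math. J. \textbf{116} (2003), 219--261.

\bibitem[Wil]{Wil} C. Williams, \emph{$P$-adic $L$-functions of Bianchi modular forms}, Proc. Lond. Math. Soc. \textbf{114} (2017), 614--656.

\bibitem[YZ]{YZ} X. Yan and X. Zhu, \emph{Main conjectures for non-CM elliptic curves at good ordinary primes}, arXiv preprint, December 2024.

\end{thebibliography}

\end{document}
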